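\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]

\begin{document}

\title[Quantum Lenard--Balescu equation with Coulomb potential]
{On the quantum Lenard--Balescu equation with Coulomb potential: well-posedness and semi-classical limit}
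\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially homogeneous quantum Lenard--Balescu equation with the exact Coulomb potential, without cutoff at small or large wave numbers. Its dielectric function comes exponentially close to zero along a surface that moves with the solution. For large stable data with Maxwellian tails, and for Boltzmann, Fermi--Dirac or Bose--Einstein statistics, we obtain two results.
(i). The Cauchy problem is locally well-posed without loss of derivatives, uniformly in the Planck constant $\hbar$ on the Landau time scale.
(ii). As long as the solution $f_L$ of the corresponding Landau--Coulomb equation stays regular and Penrose stable, the solution exists for small $\hbar$ and
$$f^\hbar=f_L+O(|\log\hbar|^{-1}).$$
For a non-degenerate gas we identify the next term of the expansion and show that the rate is sharp.
\end{abstract}

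\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Boltzmann, Landau and classical Lenard--Balescu descriptions of a Coulomb gas all contain a divergent integral, which is truncated by hand and produces the Coulomb logarithm. The quantum Lenard--Balescu equation of Balescu \cite{Ba} and Wyld and Pines \cite{WP} needs no truncation, because dynamical screening acts at large distances and quantum diffraction at small ones. To our knowledge, its solutions have been constructed only for regular potentials \cite{LB}, and even local existence has been open for the Coulomb potential.

In this article we solve the local Cauchy problem in the Coulomb case. We then derive the Landau equation from it, together with the Coulomb logarithm and the first correction.

\subsection{Setting of the problem}
Let $0<\hbar\le1$ and $\theta\in\R$. We consider
\begin{equation}\label{QLB}
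\pa_tf=\Lambda^{-1}Q_\hbar(f),\qquad f|_{t=0}=f_0,\qquad \Lambda:=1+|\log\hbar|,
\end{equation}
for $f=f(t,v)$, $v\in\R^3$. With $v'=v+\hbar k$ and $v_*'=v_*-\hbar k$, the collision operator is given by
\begin{gather*}
Q_\hbar(f)(v)=\frac2{\hbar^2}\int_{\R^3\times\R^3}\frac{\delta(k\cdot(v_*-v-\hbar k))}{|k|^4\,|\eps|^2}\,\mathcal N(f)\dd k\dd v_*,\\
\mathcal N(f)=f'f_*'(1+\theta f)(1+\theta f_*)-ff_*(1+\theta f')(1+\theta f_*'),\\
\eps=1+\frac1{\hbar|k|^2}\int_{\R^3}\frac{f(w+\hbar k/2)-f(w-\hbar k/2)}{k\cdot(v+\hbar k/2-w)+i0}\dd w .
\end{gather*}

$\bullet$ \emph{The parameters.}
\begin{enumerate}
\item The dimensionless Planck constant $\hbar$ measures the ratio of the de Broglie length to the Debye length. The factor $\Lambda^{-1}$ only fixes the unit of time.
\item The cases $\theta<0$, $\theta=0$ and $\theta>0$ are the Fermi--Dirac, Boltzmann and Bose--Einstein statistics. We treat $\theta$ and $\hbar$ as independent, which includes the scaling $\theta=\pm\hbar^3$.
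\item The function $\eps$ is the Lindhard dielectric function of the unknown $f$. As usual in the random phase approximation, there is no exchange term.
\end{enumerate}

$\bullet$ \emph{Collision coordinates.} For $n\in\Sp$ write $v=an+y$ with $a\in\R$ and $y\in n^\perp$, and set
$$F(n,a):=\int_{n^\perp}f(an+y)\dd y,\qquad G(n,a):=\int_\R\frac{F(n,x)}{x-a-i0}\dd x .$$
We usually omit $n$, and from now on a prime on a function denotes a derivative. For a function $g$ of $a$, and possibly of $y$, we put
$$g_\pm:=g(u\pm s/2),\qquad \bar g:=\tfrac12(g_++g_-),\qquad Dg:=(g_+-g_-)/s,$$
with $Dg=g'(u)$ when $s=0$. Substituting $\hbar k=sn$ and using the symmetry $n\to-n$, we find
\begin{equation}\label{omega}
Q_\hbar(f)(v)=\int_{\Sp\times\R^3}\frac{\mathcal N(f)}{|s|^3|\eps|^2}\dd v_*\dd n,\qquad \eps=1-\frac{\hbar^2}{s^2}DG(u,s),
\end{equation}
where $s=n\cdot(v_*-v)$ and $u=n\cdot(v+v_*)/2$. A collision exchanges the $n$-components of $v$ and $v_*$. In terms of the wave number $\kappa=s/\hbar$ we define
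$$\Delta(n,u,\kappa):=\kappa^2\eps=\kappa^2-DG(u,\hbar\kappa).$$
The last expression also makes sense for $\hbar=0$.

$\bullet$ \emph{Assumptions on the data.} Let $M(v)=e^{-|v|^2/2}$. We write $f=Mh$ and measure $h$ in the uniformly local Sobolev spaces $H^j_\ul$ of Kato \cite{Ka}, with norm
$$\|h\|_j:=\sup_{c\in\R^3}\|h\|_{H^j(B(c,1))}.$$
Fix an integer $N\ge7$. A triple $(\hbar,\theta,h)\in[0,1]\times\R\times H^N_\ul$ is called \emph{admissible} if
\begin{align*}
&\textbf{(A1)}\quad \inf h>0\quad\text{and}\quad\inf(1+\theta Mh)>0,\\
&\textbf{(A2)}\quad \Delta(n,u,\kappa)\ne0\quad\text{for all }n\in\Sp,\ u\in\R,\ \kappa\ge0 .
\end{align*}
We comment on these conditions.
\begin{enumerate}
\item Condition \textbf{(A2)} excludes real zeros of the dielectric function. For $\hbar=0$ it is Penrose's criterion: $\Re G'(u)<0$ whenever $F'(u)=0$.
\item Condition \textbf{(A2)} holds for every $\hbar$ if each $F(n,\cdot)$ is even with $F'<0$ on $(0,\infty)$. Indeed, $\Im\Delta=-\pi DF$ then vanishes only at $u=0$, where $\Re DG<0$. This covers all radial $f$ in our class, and all even, uniformly log-concave ones.
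\item Some control of the tail from below is needed. Since $\Re G'(u)>0$ for large $|u|$, an arbitrarily small bump that creates a critical point of $F$ far out violates Penrose's criterion. Maxwellian tails of any other temperature or mean velocity reduce to $M$ by scaling and translation.
\end{enumerate}

The expected limit of \eqref{QLB} is the Landau--Coulomb equation with the same statistics,
\begin{equation}\label{Landau}
\pa_tf=Q_L(f):=\nabla\cdot\int_{\R^3}B(v-v_*)\big[f_*(1+\theta f_*)\nabla f-f(1+\theta f)(\nabla f)_*\big]\dd v_*,\qquad f|_{t=0}=f_0,
\end{equation}
where $B(v)=\pi|v|^{-3}(|v|^2I-v\otimes v)$.

\subsection{Main results} We use the following notation.

\noindent$\bullet$ For $A\ge1$, $\cU(A)$ is the set of triples $(\hbar,\theta,h)\in[0,1]\times\R\times H^N_\ul$ such that
$$|\theta|\le A,\qquad\|h\|_{N-1}\le A,\qquad h\ge A^{-1},\qquad1+\theta Mh\ge A^{-1},\qquad|\Delta|\ge A^{-1}e^{-u^2}.$$
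Every admissible triple belongs to some $\cU(A)$; see Lemma \ref{open}.

\noindent$\bullet$ Unless a subscript indicates otherwise, the constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $A$ and $N$.

\noindent$\bullet$ We write $\lr u=(1+|u|^2)^{1/2}$, $\lr{g,\varphi}=\int g\varphi\dd v$, $L^2_2=L^2(\lr v^4\mathrm dv)$ and $\mathrm dV=\mathrm du\dd y\dd n$.

\begin{defi}\label{def}
A solution of \eqref{QLB} on $[0,T]$ is a function $f=Mh$ with $h\in L^\infty(0,T;H^N_\ul)\cap C([0,T];L^2_\ul)$, such that $(\hbar,\theta,h(t))$ is admissible for every $t$ and the time-integrated equation holds. Solutions of \eqref{Landau} are defined in the same way, with $\hbar=0$.
\end{defi}

We begin with the Cauchy problem.

\begin{thm}[Well-posedness uniformly in $\hbar$]\label{T1}
Let $0<\hbar\le1$, $(\hbar,\theta,h_0)\in\cU(A)$ and $f_0=Mh_0$.
\begin{enumerate}
\item \textbf{(Existence and uniqueness)} There is $T=T(A,N,\|h_0\|_N)>0$, independent of $\hbar$, such that \eqref{QLB} has a unique solution $f^\hbar=Mh^\hbar$ on $[0,T]$. It conserves mass, momentum and energy, and
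\begin{equation}\label{unif}
\|h^\hbar(t)\|_N\lesssim\|h_0\|_N,\qquad\|h^\hbar(t_2)-h^\hbar(t_1)\|_{L^\infty}\lesssim|t_2-t_1| .
\end{equation}
\item \textbf{(Continuation and regularity)} The solution can be continued as long as $(\hbar,\theta,h^\hbar(t))$ remains in a fixed set $\cU(A')$. If $h_0\in H^{N'}_\ul$ with $N'>N$, this regularity persists throughout the lifespan.
\end{enumerate}
\end{thm}

The next theorem gives the Landau limit on the whole interval of stability.

\begin{thm}[Semi-classical limit]\label{T2}
Let $(0,\theta_0,h_0)$ be admissible and $f_0=Mh_0$. Then \eqref{Landau} with $\theta=\theta_0$ has a unique maximal solution $f_L=Mh_L$ in the sense of Definition \ref{def}, on an interval $[0,T_*)$.
\begin{enumerate}
\item Let $T<T_*$. If $\hbar$ and $|\theta-\theta_0|$ are small enough, the solution of \eqref{QLB} exists on $[0,T]$. Moreover, with $C$ independent of $\hbar$ and $\theta$,
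\begin{equation}\label{rate}
\sup_{t\le T}\|h^\hbar(t)\|_N\le C,\qquad\sup_{t\le T}\|h^\hbar(t)-h_L(t)\|_0\le C\big(\Lambda^{-1}+|\theta-\theta_0|\big).
\end{equation}
\item If $\theta_0=0$, then $T_*$ is the first time at which the global smooth solution of the Landau--Coulomb equation violates Penrose's criterion. In particular, $T_*=\infty$ for radial data.
\end{enumerate}
\end{thm}

To describe the next order, let $j_s=\bar FDf-\bar fDF$ and $I_s=\int j_sD\varphi\dd V$ for $\varphi\in C_c^\infty(\R^3)$. Define
\begin{equation}\label{Q1}
\lr{Q_1(f),\varphi}:=\int\Xi(-G')\,j_0\,\varphi'\dd V-\int_0^\infty\big(I_s-\mathbf 1_{s<e}I_0\big)\frac{\mathrm ds}s,\qquad\Xi(x):=\frac{\Im(x\log x)}{2\Im x}.
\end{equation}
Here $x\in\mathbb C\setminus(-\infty,0]$, and $\Xi$ is extended to $x>0$ by continuity.

\begin{thm}[Asymptotic expansion]\label{T3}
In Theorem \ref{T2}, let $\theta_0=0$ and $T<T_*$, and let $\hbar\to0$ with $\Lambda\theta\to0$. Then
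$$\Lambda(f^\hbar-f_L)\rightharpoonup f_1\quad\text{weakly-$*$ in }L^\infty(0,T;L^2_2),$$
where $f_1$ is the unique distributional solution in this space of the linearized Landau equation
\begin{equation}\label{f1}
\pa_tf_1=(B*f_L):\nabla^2f_1+(B*f_1):\nabla^2f_L+16\pi^2f_Lf_1+Q_1(f_L),\qquad f_1|_{t=0}=0 .
\end{equation}
\end{thm}

\begin{rmk}
The rate $\Lambda^{-1}$ in \eqref{rate} is sharp. If $Q_1(f_0)\ne0$, then $f_1\ne0$, and the error is bounded below by a multiple of $\Lambda^{-1}$ for small $\hbar$. By \eqref{Q1},
$$Q_1(\alpha f)=\alpha^2\big(Q_1(f)-\tfrac12\log\alpha\;Q_L(f)\big),\qquad\alpha>0 .$$
So if $Q_L(f_0)\neq0$, this lower bound holds for all positive multiples of $f_0$, with at most one exception.
\end{rmk}

\begin{rmk}
No smallness or symmetry of the data is assumed. For fixed $\hbar$ the results are local in time: we do not prove global existence.
\end{rmk}

\subsection{Short review}
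For the classical Lenard--Balescu equation, Strain \cite{St} analysed the linearized Coulomb operator and showed that its kernel grows exponentially in velocity. Duerinckx and Winter \cite{DW} developed the nonlinear theory for smooth potentials. They noted that in the Coulomb case even local well-posedness near a Maxwellian was open. Jung and Nguyen \cite{JN} treated regular kernels in a periodic box. A recent account of the literature is in \cite{CGMT}.

The closest work is that of Le Bihan \cite{LB} on the quantum equation with $\theta=0$. He proved global existence near equilibrium, local existence for large data, and convergence to the classical Lenard--Balescu equation. His potentials satisfy at least $|\hat V(k)|^2\le C\lr k^{-6-\eta}$ with $\eta>0$ in dimension three, and the dielectric function is bounded away from zero. The Coulomb potential violates the first condition at both small and large $k$. It also violates the second one, for every datum in our class. The corresponding weakly damped modes are the plasmons; see Nguyen and You \cite{NY} for their linear theory.

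The Landau--Coulomb equation has been derived from the Boltzmann equation with a truncated or statically screened Rutherford cross section; see \cite{DL,AV,HY}. In those works the Coulomb logarithm comes from a prescribed parameter. Corrections beyond the logarithm are classical in formal kinetic theory \cite{GD,BPS}. Scullard et al.\ \cite{Sc} solved the isotropic equation \eqref{QLB} numerically, after replacing $\eps$ by its classical limit, and the function $\Xi$ appears in their formulas.

\subsection{Difficulties and strategy}
For large phase velocity $|u|$, the real part of $\eps$ vanishes at a wave number $\kappa\sim|u|^{-1}$, where the imaginary part has size only $|u|^3e^{-u^2/2}$. Thus $|\eps|^{-2}$ has an exponentially high and thin peak. Its position depends on $f$ and determines the length $s=\hbar\kappa$ of the jump. Each derivative of the kernel, in $u$ or with respect to $f$, costs roughly a factor $e^{u^2/2}$. We proceed in three steps.

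\underline{\it Step 1.} We split $G$ into a real part that is infinitely smooth, whatever the regularity of $f$, and a rough part that moves the peak by no more than a multiple of its width. Using only the smooth part, we cover the peak by curves $s=\sigma(u)$. Along them the kernel can be differentiated without exponential loss, and the change of variable costs no derivative of $f$.

\underline{\it Step 2.} Along each curve the operator is a divergence-form difference operator with variable step, and we estimate its commutators with derivatives. The coefficients contain one derivative too many of the marginals $F$. We recover it from the $L^2$ smoothing of the Radon transform. This use of the Radon transform is due to Duerinckx and Winter \cite{DW}; here we need a uniformly local version.

\underline{\it Step 3.} For fixed $\hbar$ the collision frequency is bounded, and a contraction argument gives a solution. An energy estimate, in which the errors are absorbed by the dissipation, then makes the lifespan independent of $\hbar$. This two-stage scheme is that of He, Lu, Pulvirenti and Zhou \cite{HLPZ} for the Uehling--Uhlenbeck equation, and it is also used in \cite{LB}.

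\subsection{Organization of the paper}
Section 2 analyses the dielectric function and constructs the curves. Section 3 contains the estimates on the collision operator. Theorem \ref{T1} is proved in Section 4, and Theorems \ref{T2} and \ref{T3} in Section 5.

\section{Analysis of the Lenard--Balescu operator}

\subsection{Weak formulation}
Let $P=\int_{n^\perp}f_+f_-\dd y$. Integrating $\mathcal N(f)$ over the component of $v_*$ orthogonal to $n$ gives $sj_s$, where
$$j_s=(\bar F+\theta P)Df-(\bar f+\theta f_+f_-)DF .$$
Exchanging $n\cdot v$ and $n\cdot v_*$ in \eqref{omega}, we obtain the first of the identities
\begin{equation}\label{weak}
\lr{Q_\hbar(f),\varphi}=-\int_0^\infty\!\!\int\frac{j_sD\varphi}{|\eps|^2}\dd V\frac{\mathrm ds}s,\qquad\lr{Q_L(f),\varphi}=-\int j_0\varphi'\dd V .
\end{equation}
The second follows from $\int_{\Sp}\delta(n\cdot v)\,n\otimes n\dd n=B(v)$. Absolute convergence of \eqref{omega} is checked in Remark \ref{bounded}.

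Write $M(v)=m(a)\mu(y)$ with $m(a)=e^{-a^2/2}$ and $\mu(y)=e^{-|y|^2/2}$. Set
$$\cR g(n,a):=\int_{n^\perp}g(an+y)\mu(y)\dd y,\qquad H:=\cR h,\qquad\Pi:=\int_{n^\perp}\mu^2h_+h_-\dd y .$$
Then $F=mH$ and $j_s=\mu m_+m_-J$, where
\begin{equation}\label{J}
J=E\,Dh-\bar hDH+\theta\big(\Pi\bar hDm-\mu h_+h_-D(mH)\big),\qquad E=\bar H+\theta\bar m\Pi .
\end{equation}
On $\cU(A)$ we have
\begin{equation}\label{E}
E=\frac12\int_{n^\perp}\mu\big[h_+(1+\theta f_-)+h_-(1+\theta f_+)\big]\dd y\sim1 .
\end{equation}

Let $\cQ(h)=M^{-1}Q_\hbar(Mh)$ and $\cQ_L(h)=M^{-1}Q_L(Mh)$. We split $\cQ=\cQ_{\le}+\cQ_>$ according to $|s|\le1$ or $|s|>1$. Testing with $\varphi/M$ gives
\begin{gather}
\lr{\cQ_\le(h),\varphi}=-\int_0^1\!\!\int KJ\,S\varphi\dd V\dd s,\label{near}\\
K:=\frac{\bar m}{s|\eps|^2},\qquad S\varphi:=D\varphi+\tau\bar\varphi,\qquad\tau:=-\frac{Dm}{\bar m}=\frac2s\tanh\frac{us}2 .\notag
\end{gather}
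For the long jumps we keep the strong form
\begin{equation}\label{far}
\cQ_>(h)(v)=\int_{\Sp}\int_{|s|>1}\frac{m(a+s)\,sJ}{|s|^3|\eps|^2}\Big|_{u=a+s/2}\dd s\dd n .
\end{equation}

\subsection{The dielectric function}
Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let
$$\cC g(a):=\int\frac{\chi(x-a)g(x)}{x-a-i0}\dd x,\qquad Z:=\cC H,\qquad\Gamma(a):=\int H(x)\frac{m(x)-m(a)\chi(x-a)}{x-a}\dd x .$$
Then
\begin{equation}\label{split}
G=\Gamma+mZ,\qquad\Im\Gamma=0,\qquad\Im Z=\pi H .
\end{equation}

\begin{lem}\label{Gamma}
Let $\varrho=\int Mh\dd v$. For every $j\ge0$, uniformly in $n$,
\begin{gather*}
\|Z\|_{H^j_\ul(\R)}\lesssim_j\|h\|_j,\qquad|\pa_a^j\Gamma|\lesssim_j\|h\|_0,\\
|\pa_a^j(\Gamma+\varrho/a)|\lesssim_j|a|^{-2-j}\|h\|_0\quad\text{for }|a|\ge1 .
\end{gather*}
\end{lem}
\begin{proof}
The Cauchy--Schwarz inequality gives $\|\cR g\|_{L^2_\ul(\R)}\lesssim\|g\|_0$. The operator $\cC$ is the convolution with a distribution supported in $[-2,2]$ whose Fourier transform is bounded. Hence, for every interval $I$,
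\begin{equation}\label{Cloc}
\|\cC g\|_{L^2(I)}\lesssim\|g\|_{L^2(I+[-2,2])}.
\end{equation}
Both operators commute with $\pa_a$, and the first bound follows.

The kernel defining $\Gamma$ is smooth and has Gaussian decay in $x$. This gives the other bounds for $|a|\le10$. For $|a|\ge10$ we differentiate under the integral. If $|x|\le|a|/2$, then $\chi(x-a)=0$ and $|\pa_a^j(\frac1{x-a}+\frac1a)|\lesssim_j|x||a|^{-2-j}$. If $|x|>|a|/2$, the kernel, the function $m(x)/a$ and all their $a$-derivatives are $O(e^{-x^2/4})$. Integration in $x$ completes the proof.
\end{proof}

Given $w\in H^N_\ul$, we denote by a dot the derivative in $\eta$ when $h$ is replaced by $h+\eta w$.

\begin{lem}\label{res}
Let $0\le\hbar\le1$, $\|h\|_{N-1}\le A$ and $h\ge A^{-1}$. There are constants $\kappa_*$ and $R$, depending only on $A$ and $N$, such that $|\Delta|\ge(1+\kappa^2)/2$ for $\kappa\ge\kappa_*$, and such that the following holds for $|u|\ge R$.
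\begin{enumerate}
\item The equation $\kappa^2=D\Gamma(u,\hbar\kappa)$ has a solution $\kappa_0=\lambda_0(n,u)/|u|$ with
$$\lambda_0\sim1,\qquad|\pa_u^j\lambda_0|\lesssim_j1,\qquad|\pa_u^j\dot\lambda_0|\lesssim_j\|w\|_0 .$$
\item If $\kappa\ge1$, then $|\Delta|\gtrsim1+\kappa^2$. If $\kappa\le1$ and $|\kappa/\kappa_0-1|\ge e^{-|u|}$, then $|\Delta|\gtrsim e^{-2|u|}$.
\item Let $\kappa=\kappa_0(1+r)$ with $|r|\le2e^{-|u|}$, and write $r=|u|^3m(u)z$. Then
\begin{equation}\label{normal}
\Delta=|u|m(u)\,(pz+Y),\qquad Y=\beta_1\bar Z+\beta_2DZ,\qquad|pz+Y|\sim\lr z .
\end{equation}
Here $p,\beta_1,\beta_2$ and $\bar m/m(u)\sim1$ are real functions of $(u,r)$ that depend on $h$ only through $\Gamma$. They are bounded together with all their derivatives, and their dots at fixed $(u,r)$ are $O(\|w\|_0)$.
\end{enumerate}
In particular, $|\Delta|\ge e^{-u^2}$ for $|u|\ge R$.
\end{lem}
\begin{proof}
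By Lemma \ref{Gamma}, $|G'(a)|\lesssim\lr a^{-2}$. This gives $\kappa_*$. It also gives $|DG|\le1/2$ for $\kappa\le\kappa_*$ and $|u|$ large, which proves the first claim in (2).

For $\lambda$ in a fixed bounded interval, put
$$\Theta(u,\lambda):=u^2D\Gamma(u,\hbar\lambda/|u|)=u^2\int_{-1/2}^{1/2}\Gamma'(u+t\hbar\lambda/|u|)\dd t .$$
By Lemma \ref{Gamma}, $\Theta-\varrho$ and all its derivatives are $O(|u|^{-1})$, and $\varrho\sim1$. For large $|u|$, the implicit function theorem gives a unique root $\lambda_0$ of $\lambda^2=\Theta$ near $\sqrt\varrho$, with bounded derivatives. Since $\Theta$ is linear in $h$, the function $\dot\Theta$ and its derivatives are $O(\|w\|_0)$. The formula $\dot\lambda_0=\dot\Theta/(2\lambda_0-\pa_\lambda\Theta)$ completes the proof of (1).

For $\kappa\le1$ we have $|\pa_\kappa D\Gamma(u,\hbar\kappa)|\lesssim|u|^{-3}$. Therefore
$$|\kappa^2-D\Gamma|\ge|\kappa-\kappa_0|\big(\kappa+\kappa_0-C|u|^{-3}\big)\gtrsim u^{-2}|\kappa/\kappa_0-1| .$$
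As $|D(mZ)|\lesssim e^{-u^2/4}$, the second claim in (2) follows from \eqref{split}.

In case (3) we have $\kappa^2-D\Gamma=u^{-2}rp=|u|m(u)pz$, where
$$p=\lambda_0\int_0^1(2\lambda-\pa_\lambda\Theta)\big|_{\lambda=\lambda_0(1+tr)}\dd t\sim1 .$$
Moreover $D(mZ)=\bar m(DZ-\tau\bar Z)$. This gives the identity in \eqref{normal}, with
$$\beta_1=\frac{\bar m}{m(u)}\frac\tau{|u|},\qquad\beta_2=-\frac{\bar m}{m(u)|u|},\qquad\frac{\bar m}{m(u)}=e^{-s^2/8}\cosh\frac{us}2,\qquad\frac\tau u=\frac{\tanh(us/2)}{us/2}.$$
Since $|u|s=\hbar\lambda_0(1+r)$, these functions have the stated bounds, and $|\beta_1|\sim1$. Finally $|Y|\lesssim1$, and
$$|\Im Y|=\pi|\beta_1\bar H+\beta_2DH|\gtrsim1$$
for large $|u|$, because $H\gtrsim1$ and $|\beta_2|\lesssim|u|^{-1}$. Hence $|pz+Y|\sim\lr z$. The last assertion follows from (2) and (3) after enlarging $R$.
\end{proof}

\begin{lem}\label{open}
Every admissible triple lies in some $\cU(A)$. Moreover, there is $\delta(A)>0$ such that, if $(\hbar,\theta,h)\in\cU(A)$, then every $(\tilde\hbar,\tilde\theta,\tilde h)\in[0,1]\times\R\times H^N_\ul$ with
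$$|\tilde\hbar-\hbar|+|\tilde\theta-\theta|+\|\tilde h-h\|_{N-1}\le\delta(A)$$
lies in $\cU(2A)$.
\end{lem}
\begin{proof}
Only the bound on $\Delta$ needs an argument. By Lemma \ref{res}, it holds outside a compact set $\{|u|\le R,\ \kappa\le\kappa_*\}$. On this set $\Delta$ is continuous in $(n,u,\kappa)$, which proves the first claim. For the second we apply Lemma \ref{res} with $2A$, and note that on the compact set $\Delta$ changes by $O(\delta)$, by Lemma \ref{Gamma}.
\end{proof}

Until the end of Section 3 we assume that $\hbar>0$ and $(\hbar,\theta,h)\in\cU(A)$. Lemma \ref{res} then gives
\begin{equation}\label{lower}
|\Delta|\gtrsim1+\kappa^2\qquad\text{if }\kappa\ge1\text{ or }|u|\le R+2 .
\end{equation}

\subsection{A change of variable}
Let $0\le\psi\le1$ be smooth, with $\psi=0$ for $|u|\le R+1$ and $\psi=1$ for $|u|\ge R+2$. We isolate the peak by the cutoff
$$\zeta:=\psi(u)\,\chi\big(e^{|u|}(\kappa/\kappa_0-1)\big).$$
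We now introduce two families of curves $s=\sigma(u)$, indexed by $n$ and a parameter $z$. Each curve carries a density $q$ and a loss factor $\omega\ge1$.

$\bullet$ \emph{Regular curves.} For $0<z\le1$ and $u\in\R$, with a large constant $C_N$,
$$\sigma=z,\qquad q_0=K,\qquad q=(1-\zeta)q_0,\qquad\omega=e^{C_N|u|},\qquad\nu(z)=\frac{z^3}{(z^2+\hbar^2)^2}.$$

$\bullet$ \emph{Resonant curves.} For $z\in\R$, with $r=|u|^3m(u)z$,
$$\sigma=\hbar\kappa_0(1+r),\qquad q_0=K\pa_z\sigma,\qquad q=\zeta q_0,\qquad\omega=\lr z^{1/4},\qquad\nu(z)=\lr z^{-3/2}.$$
A resonant curve is defined on $\{|u|>R,\ |r|<2e^{-|u|}\}$. For large $R$ this set consists of two open half-lines, and it contains the support of $q$.

Functions of $(u,s)$ are restricted to a curve by setting $s=\sigma(u)$. From now on $\pa_u$ is the derivative along the curve, and dots are taken at fixed $(n,u,y,z)$ and fixed $R$. We write $\int_*$ for the sum over both families of the integrals in $\mathrm dV\dd z$ over the support of $q$. Thus, for any integrand $U$,
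\begin{equation}\label{cov}
\int_*qU=\int_0^1\!\!\int KU\dd V\dd s,\qquad\int_*q_0|U|\le2\int_0^1\!\!\int K|U|\dd V\dd s .
\end{equation}

\begin{lem}\label{curves}
If $R$ is large enough, both families have the following properties.
\begin{enumerate}
\item We have $0<\sigma\le1$ and $|\sigma'|\le1$. For every $j\ge0$,
$$|\pa_u^j\sigma|\lesssim_j\sigma,\qquad|\pa_u^j\tau|\lesssim_j\lr u,\qquad|\pa_u^j(\dot\sigma/\sigma)|\lesssim_j\|w\|_0 .$$
\item On the support of $q$ we have $q_0\omega^2\lesssim\lr u^{-3}\nu(z)$. Moreover,
$$\int\nu\dd z\lesssim\Lambda,\qquad\int\sup_{n,u}\,(q\sigma^{-2})\dd z\lesssim\hbar^{-2}.$$
\item The density $q$ is obtained by inserting $\bar Z$ and $DZ$ into a smooth function $\mathsf q(u,\cdot,\cdot)$ that depends on $h$ only through $\Gamma$. At these arguments, the partial derivatives of $\mathsf q$ of order at most $N$ are $O(q_0\omega)$, and $\dot{\mathsf q}=O(q_0\omega\|w\|_0)$.
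\end{enumerate}
\end{lem}
\begin{proof}
\underline{\it Regular curves.} Here $\sigma$ is constant and $\dot\sigma=0$, so (1) is immediate. We have
$$q=(1-\zeta)\,\hbar^{-4}z^3\bar m\,|\Delta|^{-2},\qquad\Delta=\kappa^2-D\Gamma-\bar mDZ-\bar ZDm .$$
On the support of $1-\zeta$, Lemma \ref{res}(2) and \eqref{lower} give $|\Delta|\gtrsim e^{-2|u|}(1+\kappa^2)$. Hence $q_0\lesssim e^{-u^2/4}\nu(z)$, and (2) follows. Each derivative of $\bar m$ or of $|\Delta|^{-2}$ costs at most a factor $Ce^{2|u|}$. Also $|\pa_u^j\zeta|\lesssim e^{j|u|}$, $|\dot\zeta|\lesssim e^{|u|}\|w\|_0$ and $|D\dot\Gamma|\lesssim\|w\|_0$. This proves (3).

\underline{\it Resonant curves.} Since $|r|\le2e^{-|u|}$, we have $|\pa_u^jr|\lesssim_j|u|^j|r|\lesssim_j1$, and $\dot r=0$. The formula $\sigma=\hbar\lambda_0(1+r)/|u|$ and Lemma \ref{res} now give (1).

Next, $K\dd s=\kappa^3\bar m|\Delta|^{-2}\dd\kappa$ and $\mathrm d\kappa=\kappa_0|u|^3m(u)\dd z$. By \eqref{normal} the Gaussian factors cancel:
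\begin{equation}\label{Lorentz}
q_0=\frac{\lambda_0^4(1+r)^3}{|u|^3}\,\frac{\bar m}{m(u)}\,\frac1{|pz+Y|^2}\sim|u|^{-3}\lr z^{-2}.
\end{equation}
Together with $\sigma\sim\hbar/|u|$, this gives (2).

Since $|pz+Y|\sim\lr z$, every derivative of $|pz+Y|^{-2}$ with respect to $p$ and $Y$ is $O(\lr z^{-2})$. So $q_0$ satisfies (3), even with $\omega=1$. The cutoff $\zeta=\psi(u)\chi(e^{|u|}r)$ has zero dot. The derivative of order $j\ge1$ of its second factor is $O(|u|^j)$ and vanishes unless $e^{|u|}|r|\ge1$. In that case $|z|\ge e^{u^2/4}$, so $|u|^j\lesssim_j\omega$. This proves (3).
\end{proof}

For $|t|\le1/2$, the map $u\mapsto u+t\sigma(u)$ has derivative in $[1/2,3/2]$ and moves points by at most $1/2$. We use this change of variable freely below.

\begin{rmk}\label{bounded}
The gain and loss terms in \eqref{omega} are separately bounded by $C\hbar^{-2}M$. Indeed, divide either one by $M$ and test it against $\varphi\ge0$. By Lemma \ref{curves}(2), the part $|s|\le1$ is at most $C\int_*q\sigma^{-2}\bar\varphi\lesssim\hbar^{-2}\|\varphi\|_{L^1}$. The part $|s|>1$ is controlled by \eqref{lower}.
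\end{rmk}

\subsection{Calculus along a curve}
In a frame adapted to $n$, the symbol $\pa^\gamma$ stands for $\pa_a^i\pa_y^\beta$ on functions of $v$, and for $\pa_u^i\pa_y^\beta$ on functions restricted to a curve. The chain rule gives
\begin{equation}\label{chain}
\pa_ug_\pm=(1\pm\sigma'/2)(g')_\pm,\qquad\pa_uDg=D(g')+\frac{\sigma'}\sigma\big(\overline{g'}-Dg\big).
\end{equation}
We put
$$[g]:=|g_+|+|g_-|+\int_{-1/2}^{1/2}|g(u+t\sigma,y)|\dd t,\qquad\text{so that}\quad|Dg|\le[g'] .$$

\begin{lem}\label{comm}
Fix a curve. Let $\Phi(u,y)$ vanish for $u$ outside the support of $q$, and let $\varphi\in C_c^\infty(\R^3)$. With all integrals taken in $\mathrm du\dd y$, we have for $|\gamma|\le N$
\begin{equation}\label{comm1}
\Big|\int\Phi\,S\big((-\pa)^\gamma\varphi\big)-\int\pa^\gamma\Phi\,D\varphi\Big|\lesssim\sum_{|\gamma'|<|\gamma|}\int|\pa^{\gamma'}\Phi||D\varphi|+\sum_{|\gamma'|\le|\gamma|}\int\lr u|\pa^{\gamma'}\Phi|\,[\varphi].
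\end{equation}
Moreover,
\begin{align}
\Big|\int\Phi\,(s\pa_sS\varphi)\big|_{s=\sigma}\Big|&\lesssim\int|\Phi||D\varphi|+\int\lr u\big(|\Phi|+|\pa_u\Phi|\big)[\varphi],\label{comm2}\\
\Big|\int\Phi\,S\varphi\Big|&\lesssim\sup\big(|\pa_u\Phi|+\lr u|\Phi|\big)\,\|\varphi\|_{L^1}.\label{comm3}
\end{align}
\end{lem}
\begin{proof}
Derivatives in $y$ commute with $S$, so in \eqref{comm1} we may take $\pa^\gamma=\pa_a^i$. Let $e_\pm=(1\pm\sigma'/2)^{-1}$. By \eqref{chain} and integration by parts,
\begin{equation}\label{ibp}
\int\Psi\,\big((-\pa_a)^i\varphi\big)_\pm=\int\big((\pa_u\circ e_\pm)^i\Psi\big)\,\varphi_\pm .
\end{equation}
The functions $e_\pm-1$ and their derivatives are $O(\sigma)$. Hence
$$(\pa_u\circ e_\pm)^i\Psi=\pa_u^i\Psi+\sum_{l\le i}O(\sigma)\,\pa_u^l\Psi .$$
For the part $D$ of $S$ we take $\Psi=\Phi/\sigma$, subtract the two identities \eqref{ibp}, and use
$$\sigma\,\pa_u^l(\Phi/\sigma)=\pa_u^l\Phi+\sum_{l'<l}O(1)\,\pa_u^{l'}\Phi .$$
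For the other part we take $\Psi=\tau\Phi/2$ and use $|\pa_u^l\tau|\lesssim\lr u$. This proves \eqref{comm1}.

Next,
$$s\pa_sS\varphi=-D\varphi+\overline{\varphi'}+\frac{s\tau}4\big((\varphi')_+-(\varphi')_-\big)+(s\pa_s\tau)\bar\varphi,\qquad|s\pa_s\tau|\le2|u| .$$
Applying \eqref{ibp} with $i=1$ to the terms containing $(\varphi')_\pm$ gives \eqref{comm2}. Finally, \eqref{comm3} follows from $|\tau|\le|u|$ and
$$\int\Phi D\varphi=-\int_{-1/2}^{1/2}\Big(\int\pa_u\Big(\frac\Phi{1+t\sigma'}\Big)\varphi(u+t\sigma,y)\Big)\dd t .$$
\end{proof}

\subsection{The gain of one derivative}
For $c\in\R^3$ let $W_c(v)=e^{-\lr{v-c}}$ and $|g|_c^2=\int g^2W_c\dd v$. Then $\|g\|_0\sim\sup_c|g|_c$. For $s\le1$, the values of $W_c$ along a jump are comparable to $\bar W_c$, and $|DW_c|\lesssim\bar W_c$. Along a curve we define
$$X_j(g):=\|g\|_j+\sum_{|\gamma|\le j}\Big([\pa^\gamma g]+\big[\cR|\pa^\gamma g|\big]\Big)+\sum_{i\le j+1}[\pa_a^i\cC\cR g].$$
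Note that the last sum contains a derivative of order $j+1$.

\begin{lem}\label{Radon}
For $0\le j\le N$, uniformly in $c$ and $z$,
$$\int\lr u^{-3}X_j(g)^2\,\bar W_c\dd V\lesssim\|g\|_j^2 .$$
Consequently,
\begin{equation}\label{CS}
\int_*q_0\omega^2X_j(g)^2\,\bar W_c\lesssim\Lambda\|g\|_j^2,\qquad\int_*q_0\omega^2\lr u^2[g]^2\,\bar W_c\lesssim\Lambda|g|_c^2 .
\end{equation}
\end{lem}
\begin{proof}
We have $\int_{n^\perp}W_c(an+y)\dd y\lesssim e^{-|a-c\cdot n|/2}$. So all terms with at most $j$ derivatives are controlled by the bound $\|\cR g\|_{L^2_\ul}\lesssim\|g\|_0$ and by \eqref{Cloc}. For the remaining term we use \eqref{Cloc} again and write $\pa_a^{j+1}\cR g=\pa_a\cR\big((n\cdot\nabla)^jg\big)$. It is then enough to prove
\begin{equation}\label{gain}
\int_{\Sp}\int_\R\lr a^{-3}e^{-|a-c\cdot n|/2}\,|\pa_a\cR g|^2\dd a\dd n\lesssim\|g\|_0^2 .
\end{equation}

Write $g=\sum_{b\in\mathbb Z^3}g_b$, where $g_b$ is the restriction of $g$ to the unit cube centred at $b$. Let $\cR_0$ be the usual Radon transform. The Fourier slice theorem and the Cauchy--Schwarz inequality give
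$$\|\pa_a\cR_0g_b\|_{L^2(\Sp\times\R)}+\|\cR_0g_b\|_{L^2(\Sp\times\R)}\lesssim\|g_b\|_{L^2}.$$
On the plane $v\cdot n=a$ we have $\mu(y)=M(v-an)$. We multiply $M(v-x)$ by a smooth cutoff in $v$ and expand it in a Fourier series. On the cube centred at $b$ this gives
$$M(v-x)=\sum_{l\in\mathbb Z^3}\alpha_l(x-b)\,e^{il\cdot(v-b)},\qquad|\alpha_l(x)|+|\nabla\alpha_l(x)|\lesssim\lr l^{-4}e^{-|x|^2/4}.$$
Therefore $\cR g_b=\sum_l\alpha_l(an-b)\,\cR_0\big(e^{il\cdot(v-b)}g_b\big)$. It follows that
$$|\pa_a\cR g_b|\le e^{-|an-b|^2/4}U_b(n,a),\qquad\|U_b\|_{L^2(\Sp\times\R)}\lesssim\|g\|_0,$$
and so $|\pa_a\cR g|^2\lesssim\sum_be^{-|an-b|^2/4}U_b^2$.

The point $(c\cdot n)n$ lies on the sphere $\Sigma$ with diameter $[0,c]$. Hence $|a-c\cdot n|\ge\operatorname{dist}(an,\Sigma)$, and the left side of \eqref{gain} is at most
$$C\|g\|_0^2\sum_{b\in\mathbb Z^3}\lr b^{-3}e^{-\operatorname{dist}(b,\Sigma)/2}.$$
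Any sphere meets a ball of radius $\rho$ in area at most $4\pi\rho^2$. So for $\rho,t\ge1$ there are $O(\rho^2t)$ lattice points with $|b|\le\rho$ and $\operatorname{dist}(b,\Sigma)\le t$. The points with $\lr b\sim2^i$ thus contribute $O(2^{-i})$ to the sum, uniformly in $c$. This proves \eqref{gain}. The bounds \eqref{CS} follow by Lemma \ref{curves}(2).
\end{proof}

\subsection{Estimates of the flux}
Let $\Phi=qJ$. By \eqref{near} and \eqref{cov}, $\lr{\cQ_\le(h),\varphi}=-\int_*\Phi S\varphi$.

\begin{lem}\label{flux}
Along every curve,
\begin{align}
|\Phi|+|\pa_u\Phi|&\lesssim q_0\omega,\label{flux0}\\
|\pa^\gamma\Phi|&\lesssim q_0\omega X_N(h)&&\text{for }|\gamma|<N,\label{flux1}\\
|\pa^\gamma\Phi-qE\,D\pa^\gamma h|&\lesssim q_0\omega X_N(h)&&\text{for }|\gamma|\le N,\label{flux2}\\
|\dot\Phi-qE\,Dw|&\lesssim q_0\omega X_0(w).\label{flux3}
\end{align}
\end{lem}
\begin{proof}
Recall that $H=\pi^{-1}\Im Z$. By \eqref{J} and Lemma \ref{curves}(3), $\Phi$ is a smooth function of $(u,y)$ and of the arguments
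$$h_+,\quad h_-,\quad Dh,\quad\bar Z,\quad DZ,\quad\Pi .$$
Its partial derivatives of order at most $N$ are $O(q_0\omega)$, and its derivative with respect to $Dh$ is $qE$.

By \eqref{chain} and the Sobolev embedding, the derivatives of order at most $N-4$ of the arguments are bounded in terms of $\|h\|_{N-1}\le A$. This proves \eqref{flux0}. Since $2(N-3)>N$, each term in the chain rule for $\pa^\gamma\Phi$ has at most one factor of higher order. By \eqref{chain} and the Leibniz rule for $\Pi$, every derivative of order at most $N$ of an argument is $O(X_N(h))$, except for the derivatives of order exactly $N$ of $Dh$. For these,
$$\pa^\gamma(Dh)=D\pa^\gamma h+O(X_N(h)).$$
This proves \eqref{flux1} and \eqref{flux2}.

The dot of an argument has two parts. One comes from the motion of $\sigma$. It equals $\dot\sigma/\sigma$ times $s\pa_s$ of the argument, and is $O(\|w\|_0)$. The other is the variation at fixed $s$. It equals $Dw$ for the argument $Dh$, and is $O(X_0(w))$ for the others. Together with the bound on $\dot{\mathsf q}$, this gives \eqref{flux3}.
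\end{proof}

\section{Uniform estimates in uniformly local Sobolev spaces}

This section is devoted to the following theorem.

\begin{thm}\label{op}
Let $\hbar>0$, $(\hbar,\theta,h)\in\cU(A)$ and $c\in\R^3$.
\begin{enumerate}
\item We have
\begin{equation}\label{energy}
\|\cQ(h)\|_N\lesssim_\hbar\|h\|_N,\qquad\sum_{|\gamma|\le N}\lr{\pa^\gamma\cQ(h),W_c\pa^\gamma h}\lesssim\Lambda\|h\|_N^2 .
\end{equation}
\item If $(\hbar,\theta,h+\eta w)\in\cU(A)$ for all $\eta\in[0,1]$, then
\begin{equation}\label{Lip}
\|\cQ(h+w)-\cQ(h)\|_0\lesssim_\hbar\|w\|_0,\qquad\lr{\cQ(h+w)-\cQ(h),W_cw}\lesssim\Lambda\|w\|_0^2 .
\end{equation}
\item The function $\cQ_L(h)$ is affine in $\theta$, with coefficients that are $O(1)$ in $L^\infty$, and
\begin{equation}\label{cons}
\|\cQ(h)-\Lambda\cQ_L(h)\|_{L^\infty}\lesssim1 .
\end{equation}
\end{enumerate}
\end{thm}

The proof uses the dissipation form
$$\cD(g_1,g_2):=\Lambda^{-1}\int_0^1\!\!\int KE\,Dg_1Dg_2\,\bar W_c\dd V\dd s,\qquad\cD(g):=\cD(g,g).$$
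By \eqref{E}, \eqref{cov} and Lemma \ref{curves}(2),
\begin{equation}\label{diss}
\int_*q_0|Dg|^2\,\bar W_c\lesssim\Lambda\cD(g),\qquad\cD(g)\lesssim\hbar^{-2}|g|_c^2 .
\end{equation}
We also use
\begin{equation}\label{Leib}
D(W_cg)=\bar W_cDg+O(\bar W_c[g]),\qquad[W_cg]\lesssim\bar W_c[g].
\end{equation}

\subsection{The long jumps}
Fix $n$ and $|s|>1$ in \eqref{far}. The quantity $sJ$ is a polynomial in $h_\pm$, $H_\pm$, $\Pi$, $m_\pm$ and $\mu$. Also,
$$\eps=1-\hbar^2s^{-3}\big(G(a+s)-G(a)\big),$$
and $|\eps|\gtrsim1$ by \eqref{lower}. As functions of $v$, all these factors are $O(1)$ in $L^\infty$ and $O(\|h\|_N)$ in $H^N_\ul$. Their variations with $h$ are $O(\|w\|_0)$ in $L^2_\ul$. These bounds are uniform in $(n,s)$, because the norms are translation invariant. We apply the Moser product and composition estimates on unit balls and integrate against $|s|^{-3}\dd s\dd n$. This gives
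\begin{equation}\label{farest}
\|\cQ_>(h)\|_{L^\infty}\lesssim1,\qquad\|\cQ_>(h)\|_N\lesssim\|h\|_N,\qquad\|\cQ_>(h+w)-\cQ_>(h)\|_0\lesssim\|w\|_0 .
\end{equation}

\subsection{The energy estimate}
\begin{proof}[Proof of Theorem \ref{op}(1)]
Let $|\gamma|\le N$ and $\varphi\in C_c^\infty$. By \eqref{comm1}, \eqref{flux1} and \eqref{flux2},
$$\Big|\lr{\pa^\gamma\cQ_\le(h),\varphi}+\int_*qE\,D\pa^\gamma h\,D\varphi\Big|\lesssim\int_*q_0\omega X_N(h)\big(|D\varphi|+\lr u[\varphi]\big)+\sum_{|\gamma'|\le N}\int_*q_0\lr u|D\pa^{\gamma'}h|\,[\varphi].$$
This holds for derivatives in a fixed frame: for each $n$, such a derivative is a linear combination, with bounded coefficients, of derivatives in the adapted frame.

Take $\varphi=W_cg$ with $g\in C_c^\infty$. We use \eqref{Leib}, apply the Cauchy--Schwarz inequality with \eqref{CS} and \eqref{diss}, and add \eqref{farest}. The result is
\begin{equation}\label{master}
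\big|\Lambda^{-1}\lr{\pa^\gamma\cQ(h),W_cg}+\cD(\pa^\gamma h,g)\big|\lesssim\|h\|_N\big(|g|_c+\cD(g)^{1/2}\big)+|g|_c\sum_{|\gamma'|\le N}\cD(\pa^{\gamma'}h)^{1/2}.
\end{equation}
The second inequality in \eqref{diss} and duality give the first bound in \eqref{energy}. They also show that \eqref{master} extends to every $g$ with $|g|_c<\infty$. We may therefore take $g=\pa^\gamma h$ and sum over $\gamma$. By Young's inequality, the dissipation terms on the right are absorbed by $\sum_\gamma\cD(\pa^\gamma h)$. This gives the second bound.
\end{proof}

\subsection{The difference estimate}
\begin{proof}[Proof of Theorem \ref{op}(2)]
We differentiate $\lr{\cQ_\le(h+\eta w),\varphi}=-\int_*\Phi S\varphi$ in $\eta$. The radius $R$ and the domains of the curves do not depend on $\eta$. The curves themselves move, so
$$\frac{\mathrm d}{\mathrm d\eta}\lr{\cQ_\le(h+\eta w),\varphi}=-\int_*\dot\Phi\,S\varphi-\int_*\frac{\dot\sigma}\sigma\,\Phi\,(s\pa_sS\varphi).$$
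Differentiation under the integral is allowed: for fixed $w$ and $\varphi$, the integrands are bounded by a multiple of $\nu(z)$ and have bounded support in $(u,y)$.

We apply \eqref{flux3} to the first term. To the second we apply \eqref{comm2}, \eqref{flux0} and Lemma \ref{curves}(1). Since $\|w\|_0\le X_0(w)$, we obtain
$$\Big|\frac{\mathrm d}{\mathrm d\eta}\lr{\cQ_\le(h+\eta w),\varphi}+\int_*qE\,DwD\varphi\Big|\lesssim\int_*q_0\omega X_0(w)\big(|D\varphi|+\lr u[\varphi]\big)+\int_*q_0\lr u|Dw|\,[\varphi].$$
Let $\cD_\eta$ be the dissipation form associated with $h+\eta w$. Taking $\varphi=W_cg$ and arguing as for \eqref{master}, we find
\begin{multline*}
\Big|\Lambda^{-1}\lr{\cQ(h+w)-\cQ(h),W_cg}+\int_0^1\cD_\eta(w,g)\dd\eta\Big|\\
\lesssim\int_0^1\Big(\|w\|_0\big(|g|_c+\cD_\eta(g)^{1/2}\big)+|g|_c\,\cD_\eta(w)^{1/2}\Big)\dd\eta .
\end{multline*}
The first bound in \eqref{Lip} follows from \eqref{diss} by duality. The second follows by taking $g=w$ and using Young's inequality.
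\end{proof}

\subsection{The Coulomb logarithm}
\begin{proof}[Proof of Theorem \ref{op}(3)]
By \eqref{comm3}, \eqref{flux0} and Lemma \ref{curves}(2), the curves with parameter $z$ contribute $O(\nu(z))$ to $\cQ_\le(h)$ in $L^\infty$. So the resonant curves, and the regular curves with $z\le\hbar$, contribute $O(1)$ in total. By \eqref{farest}, so do the long jumps.

For $\hbar<s\le1$ we have $\zeta=0$ and $|\eps|\gtrsim1$. Hence
$$\big||\eps|^{-2}-1\big|+\big|\pa_u|\eps|^{-2}\big|\lesssim\hbar^2s^{-2}.$$
By \eqref{comm3}, replacing $K$ by $\bar m/s$ in this range produces an error of at most $C\int_\hbar^1\hbar^2s^{-3}\dd s\lesssim1$. We arrive at
$$\cQ(h)=\int_\hbar^1\mathcal L_s\frac{\mathrm ds}s+O_{L^\infty}(1),\qquad\lr{\mathcal L_s,\varphi}:=-\int\bar mJ\,S\varphi\dd V .$$
For constant $s$, the operator $D$ is skew-adjoint and the average is self-adjoint. Thus
$$\mathcal L_s=\int_{\Sp}\big(D(\bar mJ)-\overline{\tau\bar mJ}\,\big)\dd n .$$
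The function $h$ is bounded in $C^3$, and $\bar m$ has Gaussian decay. So $\pa_u(\bar mJ)$ and $\tau\bar mJ$ are bounded and Lipschitz in $(u,s)\in\R\times[0,1]$, uniformly in $(n,y)$. It follows that $\|\mathcal L_s-\mathcal L_0\|_{L^\infty}\lesssim s$. It also follows that $\mathcal L_0$ is affine in $\theta$ with bounded coefficients. By \eqref{weak}, $\mathcal L_0=\cQ_L(h)$. Since $\int_\hbar^1s^{-1}\dd s=\Lambda-1$, this proves \eqref{cons}.
\end{proof}

\section{Well-posedness and propagation of regularity}

We use the interpolation inequality
\begin{equation}\label{interp}
\|g\|_{N-1}\lesssim\|g\|_0^{1/N}\|g\|_N^{1-1/N}.
\end{equation}
It shows that for every solution $h$ is continuous in time with values in $H^{N-1}_\ul$. By Lemma \ref{open}, a solution therefore stays in a single set $\cU(A)$ on each compact time interval.

\begin{proof}[Proof of Theorem \ref{T1}]
\underline{\it Step 1: Existence for fixed $\hbar$.} Let $\delta=\delta(A)$ be given by Lemma \ref{open}. The set
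$$\mathcal B=\{h\in H^N_\ul:\ \|h-h_0\|_{N-1}\le\delta\}$$
is convex, and the corresponding triples lie in $\cU(2A)$. Consider the functions $h\in C([0,t_0];L^2_\ul)$ with $\sup_t\|h(t)-h_0\|_N\le\delta$. By lower semicontinuity of $\|\cdot\|_N$, they form a complete metric space for the distance $\sup_t\|h(t)-\tilde h(t)\|_0$. By the first bounds in \eqref{energy} and \eqref{Lip}, the map
$$h\longmapsto h_0+\Lambda^{-1}\int_0^t\cQ(h(t'))\dd t'$$
is a contraction of this space into itself, provided that $t_0=t_0(\hbar,A,N,\|h_0\|_N)$ is small. Its fixed point is a solution.

Any two solutions that agree at some time stay for a short while in a common set of the form $\mathcal B$. Uniqueness thus follows from \eqref{Lip}. By Remark \ref{bounded}, the usual symmetrization of \eqref{omega} against $1$, $v$ and $|v|^2$ is justified. It gives the conservation laws.

\underline{\it Step 2: A priori bounds.} Suppose that the solution lies in $\cU(A')$ on $[0,T]$. By \eqref{energy}, $h$ is Lipschitz in time with values in $H^N_\ul$, and
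$$\sum_{|\gamma|\le N}|\pa^\gamma h(t)|_c^2\le\sum_{|\gamma|\le N}|\pa^\gamma h_0|_c^2+C\int_0^t\|h(t')\|_N^2\dd t' .$$
We take the supremum over $c$ and apply Gr\"onwall's inequality. Together with Theorem \ref{op}(3), this gives
\begin{equation}\label{apriori}
\|h(t)\|_N\le Ce^{Ct}\|h_0\|_N,\qquad\|\pa_th\|_{L^\infty}\le C,\qquad C=C(A',N).
\end{equation}
The time step $t_0$ of Step 1 is therefore bounded below on $[0,T]$, which proves the continuation criterion.

A solution of class $N$ on $[0,T]$ satisfies the inequalities that define some $\cU(A'')$ at level $N+1$. If $h_0\in H^{N+1}_\ul$, the criterion at that level and uniqueness show that the solution is of class $N+1$ on $[0,T]$. Induction proves (2).

\underline{\it Step 3: The uniform lifespan.} As long as $h(t)\in\mathcal B$ and $t\le1$, the bounds \eqref{apriori} with $A'=2A$ and \eqref{interp} give
\begin{equation}\label{stay}
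\|h(t)-h_0\|_{N-1}\lesssim t^{1/N}\|h_0\|_N^{1-1/N}.
\end{equation}
Choose $T\le1$, independently of $\hbar$, so that this bound is at most $\delta/2$ on $[0,T]$. By continuity and Step 2, the solution exists and stays in $\mathcal B$ on $[0,T]$. The bounds \eqref{unif} follow from \eqref{apriori}.
\end{proof}

\section{Asymptotic formula}

We start with a stability estimate that is uniform in $\hbar$.

\begin{lem}\label{stab}
Let $h_1,h_2\in L^\infty(0,T;H^N_\ul)\cap C([0,T];L^2_\ul)$ have the same initial value and satisfy
$$\pa_th_i=\Lambda^{-1}\cQ(h_i)+\mathsf e_i,\qquad i=1,2 .$$
Suppose that $(\hbar,\theta,h)\in\cU(A)$ for every $t$ and every $h$ on the segment $[h_1(t),h_2(t)]$. Then
$$\sup_{t\le T}\|h_1-h_2\|_0\lesssim_T\sup_{t\le T}\big(\|\mathsf e_1\|_0+\|\mathsf e_2\|_0\big).$$
\end{lem}
\begin{proof}
Let $w=h_1-h_2$. By \eqref{Lip}, $\frac{\mathrm d}{\mathrm dt}|w|_c^2\lesssim\|w\|_0^2+\|\mathsf e_1-\mathsf e_2\|_0^2$. We integrate in time, take the supremum over $c$ and apply Gr\"onwall's inequality.
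\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\underline{\it Step 1: The Landau solution.} Let $(0,\theta_0,h_0)\in\cU(A)$, $\delta=\delta(A)$ and $\theta=\theta_0$. If $\hbar\le\delta/2$ and $\|h-h_0\|_{N-1}\le\delta/2$, then $(\hbar,\theta_0,h)\in\cU(2A)$. By Theorem \ref{T1} and \eqref{stay}, the solutions $h^\hbar$ stay in this ball, and are bounded in $H^N_\ul$, on a common interval $[0,T_0]$.

Let $\hbar'<\hbar$. Applying \eqref{cons} for both parameters, we see that $h^{\hbar'}$ solves the equation with parameter $\hbar$ up to an error $O(\Lambda^{-1})$. By Lemma \ref{stab} and \eqref{interp}, the family $h^\hbar$ converges in $C([0,T_0];H^{N-1}_\ul)$ as $\hbar\to0$. By \eqref{cons}, its limit gives a solution of \eqref{Landau}.

Any two solutions of \eqref{Landau} solve \eqref{QLB} up to errors $O(\Lambda^{-1})$. If they agree at some time, we apply Lemma \ref{stab} on a short interval and let $\hbar\to0$. This proves uniqueness and defines the maximal solution.

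\underline{\it Step 2: Convergence up to any $T<T_*$.} Choose $A$ such that $(0,\theta_0,h_L(t))\in\cU(A)$ on $[0,T]$. Let $\delta=\delta(A)$ and $\hbar+|\theta-\theta_0|\le\delta/2$. By Theorem \ref{op}(3), $h_L$ solves the equation for $h^\hbar$ up to an error $O(\Lambda^{-1}+|\theta-\theta_0|)$.

As long as $\|h^\hbar-h_L\|_{N-1}\le\delta/2$, the segment between the two functions lies in $\cU(2A)$. Then \eqref{apriori} and Lemma \ref{stab} give \eqref{rate}. By \eqref{interp}, this improves the assumed bound to $\delta/4$ when $\hbar$ and $|\theta-\theta_0|$ are small. A continuity argument and Theorem \ref{T1}(2) prove (1).

\underline{\it Step 3: The time $T_*$ when $\theta_0=0$.} We use two known results. If $0\le f_0\le CM$, the Landau--Coulomb equation has a global classical solution $f$, which is bounded on bounded time intervals and bounded in the Schwartz class on compact subsets of $(0,\infty)$ (Guillen and Silvestre \cite[Theorem 1.2 and Section 2]{GS}). Bounded weak solutions of finite mass and energy are unique (Fournier \cite{Fo}). In particular, $f=Mh_L$ on $[0,T_*)$.

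Suppose that $T_*<\infty$, and put $\mathbb A=B*f\ge0$. Since $Q_L(f)=\mathbb A:\nabla^2f+8\pi^2f^2$, we have
$$\pa_th_L=\mathbb A:\nabla^2h_L-2\mathbb Av\cdot\nabla h_L+\big(\mathbb Av\cdot v-\operatorname{tr}\mathbb A+8\pi^2f\big)h_L .$$
The identity $B(v)v=0$ gives $\mathbb Av=B*(vf)$ and $\mathbb Av\cdot v=\sum_{i,j}B_{ij}*(v_iv_jf)$. So on $[T_*/2,T_*]$ the coefficients are bounded together with all their $v$-derivatives. By the maximum principle, $h_L$ stays bounded below by a positive constant up to $T_*$.

The norm $\|h_L\|_N$ also stays bounded, by Oleinik's energy argument \cite{OR}, which we recall. Apply $\pa^\gamma$ with $|\gamma|\le N$, and test with $\xi\,\pa^\gamma h_L$, where $\xi\ge0$ is a translate of a fixed bump function. Since $\mathbb A\ge0$, integration by parts bounds the terms with undifferentiated coefficients from above by $C\|h_L\|_N^2$. The only other terms with more than $N$ derivatives have the following form, with $g=\pa^{\gamma-e_l}h_L$:
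$$\int\xi\,(\pa_l\mathbb A:\nabla^2g)\,\pa_lg\dd v=\frac12\int\pa_l(\xi\pa_l\mathbb A)\nabla g\cdot\nabla g\dd v-\int\big(\nabla\cdot(\xi\pa_l\mathbb A)\big)\cdot\nabla g\;\pa_lg\dd v .$$
They are also at most $C\|h_L\|_N^2$. We take the supremum over the translates and apply Gr\"onwall's inequality.

Thus $f(T_*)/M$ belongs to $H^N_\ul$ and satisfies \textbf{(A1)}. If it satisfied Penrose's criterion, Step 1 would extend the solution beyond $T_*$. So the criterion fails at $T_*$. For radial data, $f$ remains radial by uniqueness, and the criterion cannot fail.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
In this proof, $Q_L$ and $j_s$ are taken with $\theta=0$.

\underline{\it Step 1: The finite part of the operator.} Fix $t\le T$ and $\varphi\in C_c^\infty$. We claim that
\begin{equation}\label{finite}
\lr{Q_\hbar(f^\hbar)-\Lambda Q_L(f^\hbar),\varphi}\longrightarrow\lr{Q_1(f_L),\varphi}.
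\end{equation}
By \eqref{rate} and \eqref{interp}, $h^\hbar\to h_L$ in $H^{N-1}_\ul$. For $s\le1$, only bounded values of $u$ occur in \eqref{weak}. By the definition of $\cU(A)$ and \eqref{lower}, we have $|\Delta|\gtrsim_\varphi1+\kappa^2$ on the whole domain of integration. In particular $|\eps|^{-2}$ is bounded there, and it tends to $1$ for each $s>0$. The terms containing $\theta$ contribute $O_\varphi(\Lambda|\theta|)$, which tends to zero.

Write
$$j_sD\varphi=\big(j_sD\varphi-\mathbf 1_{s<1}j_0\varphi'\big)+\mathbf 1_{s<1}j_0\varphi' .$$
The first part is $O_\varphi(\min(s,s^{-2}))$ in $L^1(\mathrm dV)$. By dominated convergence, its contribution to \eqref{weak} tends to $-\int_0^\infty(I_s-\mathbf 1_{s<1}I_0)s^{-1}\dd s$, evaluated at $f_L$. For the second part we compute
$$\int_0^1\frac{\mathrm ds}{s|\eps|^2}-|\log\hbar|=\int_0^{1/\hbar}\Big(\frac{\kappa^3}{|\Delta|^2}-\frac{\mathbf 1_{\kappa>1}}\kappa\Big)\dd\kappa\longrightarrow\int_0^\infty\Big(\frac{\kappa^3}{|\kappa^2-G'|^2}-\frac{\mathbf 1_{\kappa>1}}\kappa\Big)\dd\kappa=-\Xi(-G').$$
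The limit is justified because the integrand is $O_\varphi(\lr\kappa^{-3})$. The last equality follows from partial fractions in the variable $\kappa^2$. Finally, $\lr{Q_L(f),\varphi}=-I_0$ and $\Lambda-|\log\hbar|=\int_1^es^{-1}\dd s$. Comparing with \eqref{Q1} proves \eqref{finite}. By Theorem \ref{op}(3), the left side of \eqref{finite} is bounded uniformly in $t$.

\underline{\it Step 2: Passage to the limit.} Let $g^\hbar=\Lambda(f^\hbar-f_L)$ and $\mathbb A=B*f_L$. Then
$$\pa_tg^\hbar=\mathbb A:\nabla^2g^\hbar+(B*g^\hbar):\nabla^2f^\hbar+8\pi^2(f^\hbar+f_L)g^\hbar+Q_\hbar(f^\hbar)-\Lambda Q_L(f^\hbar),\qquad g^\hbar|_{t=0}=0 .$$
By \eqref{rate}, $g^\hbar$ is bounded in $L^\infty(0,T;L^2_2)$. Also $f^\hbar\to f_L$ in $C^2$, uniformly in time, and $\|B*g\|_{L^\infty}\lesssim\|g\|_{L^2_2}$. With Step 1, it follows that every weak-$*$ limit point of $g^\hbar$ solves \eqref{f1}.

\underline{\it Step 3: Uniqueness for \eqref{f1}.} The difference $g$ of two solutions satisfies
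$$\pa_tg=\mathbb A:\nabla^2g+\mathcal Tg,\qquad g|_{t=0}=0,$$
where $\mathcal T$ is bounded on $L^2_2$, uniformly in time. The matrix $\mathbb A$ is bounded in $C^2$. It is locally uniformly elliptic, because $f_L\gtrsim M$.

We write the equation in divergence form and mollify it in $v$. By Friedrichs' commutator lemma, the error is the divergence of a field that is bounded in $L^2_{\rm loc}$. The local energy estimate then gives $g\in L^2(0,T;H^1_{\rm loc})$. We may therefore test the equation with $\xi g$, where $\xi=\lr v^4\chi(|v|/\rho)$ and $\rho\ge1$. This gives
$$\frac{\mathrm d}{\mathrm dt}\int\xi g^2\dd v\le\sum_{i,j}\int\pa_i\pa_j(\xi\mathbb A_{ij})\,g^2\dd v+2\int\xi g\,\mathcal Tg\dd v\le C\|g\|_{L^2_2}^2,$$
with $C$ independent of $\rho$. Letting $\rho\to\infty$ and applying Gr\"onwall's inequality, we get $g=0$. Hence the whole family $g^\hbar$ converges to $f_1$.
\end{proof}

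\begin{thebibliography}{99}

\bibitem{AV} R. Alexandre and C. Villani, \emph{On the Landau approximation in plasma physics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).

\bibitem{Ba} R. Balescu, \emph{Approach to equilibrium of a quantum plasma}, Phys. Fluids 4 (1961).

\bibitem{BPS} L. S. Brown, D. L. Preston and R. L. Singleton Jr., \emph{Charged particle motion in a highly ionized plasma}, Phys. Rep. 410 (2005).

\bibitem{CGMT} J. A. Carrillo, T. S. Gutleb, A. Medaglia and Y. Tang, \emph{A particle method for the space homogeneous Lenard--Balescu equation}, arXiv:2611.30808.

\bibitem{DL} P. Degond and B. Lucquin-Desreux, \emph{The Fokker--Planck asymptotics of the Boltzmann collision operator in the Coulomb case}, Math. Models Methods Appl. Sci. 2 (1992).

\bibitem{DW} M. Duerinckx and R. Winter, \emph{Well-posedness of the Lenard--Balescu equation with smooth interactions}, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2111.13320.

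\bibitem{Fo} N. Fournier, \emph{Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential}, Comm. Math. Phys. 299 (2010).

\bibitem{GD} H. A. Gould and H. E. DeWitt, \emph{Convergent kinetic equation for a classical plasma}, Phys. Rev. 155 (1967).

\bibitem{GS} N. Guillen and L. Silvestre, \emph{The Landau equation does not blow up}, Acta Math. 234 (2025); arXiv:2311.09420.

\bibitem{HLPZ} L.-B. He, X. Lu, M. Pulvirenti and Y.-L. Zhou, \emph{On semi-classical limit of spatially homogeneous quantum Boltzmann equation: asymptotic expansion}, arXiv preprint (2023).

\bibitem{HY} L. He and X. Yang, \emph{Well-posedness and asymptotics of grazing collisions limit of Boltzmann equation with Coulomb interaction}, SIAM J. Math. Anal. 46 (2014).

\bibitem{JN} J. Jung and T. T. Nguyen, \emph{Regular Lenard--Balescu equations in a periodic box}, arXiv:2605.27802.

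\bibitem{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Ration. Mech. Anal. 58 (1975).

\bibitem{LB} C. Le Bihan, \emph{Around the quantum Lenard--Balescu equation}, arXiv:2501.06544.

\bibitem{NY} T. T. Nguyen and C. You, \emph{Plasmons for the Hartree equations with Coulomb interaction}, arXiv:2306.03800.

\bibitem{OR} O. A. Oleinik and E. V. Radkevich, \emph{Second Order Equations with Nonnegative Characteristic Form}, Plenum Press, 1973.

\bibitem{Sc} C. R. Scullard, A. P. Belt, S. C. Fennell, M. R. Jankovi\'c, N. Ng, S. Serna and F. R. Graziani, \emph{Numerical solution of the quantum Lenard--Balescu equation for a non-degenerate one-component plasma}, Phys. Plasmas 23 (2016); arXiv:1604.08165.

\bibitem{St} R. M. Strain, \emph{On the linearized Balescu--Lenard equation}, Comm. Partial Differential Equations 32 (2007).

\bibitem{WP} H. W. Wyld Jr. and D. Pines, \emph{Kinetic equation for plasma}, Phys. Rev. 127 (1962).

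\end{thebibliography}

\end{document}
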